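\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scp}[2]{\langle #1,#2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
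\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Optimal semiclassical commutator bounds\\ for the many-body electron gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\gamma$ be the one-particle density matrix of an exact ground state or Gibbs state of a dense three dimensional Fermi gas with Coulomb repulsion. We prove that the commutators $[\gamma,e^{i\scp{\xi}{x}}]$ and $[\gamma,-i\hbar\nabla]$ have trace norm of order $\hbar\Tr\gamma$. This is the semiclassical structure assumed by Benedikter, Porta and Schlein, now for the interacting system itself. The constants are uniform in the temperature and in the size of the system, so the thermodynamic limit is included. The main step is a local law: in every ball of the size of the screening length, the electric potential of the particles agrees with Thomas--Fermi theory up to $\mathcal O(\hbar)$ in mean square.
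\end{abstract}

\section{Introduction and main results}

We consider spinless fermions in $\R^3$ with the Hamiltonian
\begin{equation}\label{ham}
\cH=\sum_i\big(-\hbar^2\Delta_{X_i}+V(X_i)\big)+\hbar^3\sum_{i<i'}\frac1{|X_i-X_{i'}|},
\end{equation}
acting in the fermionic Fock space over $L^2(\R^3)$. The chemical potential is included in $V$. By an \emph{equilibrium state} at temperature $T\in(0,1]$ we mean the Gibbs state $\Gamma=e^{-\cH/T}/\Tr e^{-\cH/T}$. For $T=0$ we mean any state $\Gamma$ which is supported in the lowest eigenspace of $\cH$ and commutes with the particle number $\cN$. We write $\E[A]=\Tr[A\Gamma]$. The one-particle density matrix $\gamma$ has the kernel $\gamma(x,y)=\E[a_y^*a_x]$, and our aim is to estimate the trace norms of
\begin{align*}
[\gamma,x_j],&&[\gamma,Q_j]&&\text{and}&&[\gamma,e^{i\scp{\xi}{x}}],
\end{align*}
where $Q_j=-i\hbar\partial_{x_j}$.

The conditions on $V$ are expressed through its Thomas--Fermi potential. Let $f_T(s)=(1+e^{s/T})^{-1}$, $f_0=\one_{(-\infty,0]}$ and
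\[
n_T(s)=\frac1{(2\pi)^3}\int_{\R^3}f_T(p^2+s)\,dp .
\]

\begin{assumption}\label{ass}
There are a real function $U\in C^3(\R^3)$, a non-empty bounded open set $\Omega$ and a number $C_0\ge1$ such that, with $d(x)=\dist(x,\Omega)$ and $L=1+\operatorname{diam}\Omega$,
\begin{enumerate}[$1)$]
\item $U=V+|x|^{-1}*n_T(U)$.
\item $|\partial^\alpha U|\le C_0$ for $|\alpha|=2,3$.
\item $U\le-1/C_0$ in $\Omega$, and $U\ge d^2/C_0-C_0$ in $\R^3$.
\item $|\Omega\cap B(x,R)|\ge R^3/C_0$ for all $x\in\Omega$ and $1\le R\le L$.
\end{enumerate}
\end{assumption}

The first condition is the Thomas--Fermi equation. The third says that the Thomas--Fermi gas fills $\Omega$ and is confined near it, and the fourth says that $\Omega$ is not thin. Nothing is assumed about the size $L$.

Two examples should be kept in mind. For a fixed trap such as $V=|x|^2-\mu$, the size $L$ is bounded and there are about $\hbar^{-3}$ particles. This is the mean-field regime. We may also prescribe any $U$ obeying $2)$--$4)$ and let $1)$ define $V$. If $U=-1$ in a large ball and $U$ grows quadratically outside, we obtain a piece of jellium surrounded by a wall. A non-constant $U$ gives an inhomogeneous background. The unit of length is then the screening length and the Wigner--Seitz parameter $r_s$ is of order $\hbar^2$. Thus $L\to\infty$ with $\hbar$ fixed is the thermodynamic limit at a fixed high density.

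\begin{thm}\label{main}
There are $\hbar_0>0$ and $C>0$, depending only on $C_0$, with the following property. Let $\hbar\in(0,\hbar_0]$ and $T\in[0,1]$, and let $V$ satisfy Assumption~\ref{ass}. Then for every equilibrium state, all $\xi\in\R^3$ and $j\in\{1,2,3\}$,
\begin{equation}\label{main.global}
\norm{[\gamma,e^{i\scp{\xi}{x}}]}_1\le C(1+|\xi|)\,\hbar\Tr\gamma\quad\text{and}\quad\norm{[\gamma,Q_j]}_1\le C\hbar\Tr\gamma .
\end{equation}
Moreover, for every ball $B\subset\R^3$ of radius one,
\begin{equation}\label{main.local}
\norm{\one_B[\gamma,x_j]\one_B}_1+\norm{\one_B[\gamma,Q_j]\one_B}_1\le C\hbar^{-2}.
\end{equation}
\end{thm}

The power of $\hbar$ in the first bound cannot be improved, see Remark~\ref{optimal}. The theorem rests on a sharp local form of Thomas--Fermi theory. Let $\hat\rho=\hbar^3\sum_i\delta_{X_i}$ be the empirical density, $\rho(x)=\hbar^3\gamma(x,x)$ its expectation, and $h=-\hbar^2\Delta+U$.

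\begin{thm}\label{locallaw}
In the setting of Theorem~\ref{main} we have, for every ball $B$ of radius one,
\begin{equation}\label{law.pot}
\int_B\E\Big[\big(V+|\cdot|^{-1}*\hat\rho-U\big)^2(x)\Big]dx\le C\hbar^2,\qquad\int_B|\rho-n_T(U)|\,dx\le C\hbar,
\end{equation}
and
\begin{equation}\label{law.gamma}
\norm{\one_B(\gamma-f_T(h))\one_B}_1\le C\hbar^{-2},\qquad\norm{\gamma-f_T(h)}_1\le C\hbar^{-2}|\Omega| .
\end{equation}
Furthermore $C^{-1}|\Omega|\le\hbar^3\Tr\gamma\le C|\Omega|$.
\end{thm}

In a fixed trap we can also prescribe the number of particles.

\begin{corollary}\label{cor}
Let $V_0\in C^3(\R^3)$ have bounded second and third derivatives and satisfy $V_0\ge c|x|^2-1/c$ for some $c>0$. Let $\hbar=N^{-1/3}$ and let $\gamma$ belong to any ground state of
\[
\sum_{i=1}^N\big(-\hbar^2\Delta_{X_i}+V_0(X_i)\big)+\frac1N\sum_{i<i'}\frac1{|X_i-X_{i'}|}\quad\text{in }\textstyle\bigwedge^NL^2(\R^3).
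\]
Then for all sufficiently large $N$ and all $\xi\in\R^3$,
\[
\norm{[\gamma,x_j]}_1+\norm{[\gamma,Q_j]}_1\le CN\hbar\quad\text{and}\quad\norm{[\gamma,e^{i\scp{\xi}{x}}]}_1\le C|\xi|N\hbar .
\]
Moreover $\norm{\gamma-\one_{(-\infty,0]}(-\hbar^2\Delta+U)}_1\le CN\hbar$, where $U$ solves the Thomas--Fermi equation with $V=V_0-\mu$ and $\mu$ is such that $\int n_0(U)=1$.
\end{corollary}

These results are proved in Section~\ref{sec.proof}. The argument has three parts. In the first we write $\gamma$ as a compression of the Fermi function of the many-body Liouville operator. The monotonicity of the Fermi function then gives a \emph{local} energy inequality, without any trial state. It takes the form of a differential inequality for the mean square of the potential, and it yields the first bound in \eqref{law.pot} with the constant $CL^2$.

The second part removes the factor $L^2$ by a multiscale argument. The differential inequality shows that the expectation of the potential is screened, but says little about its fluctuations. We recover these from the response to a small test charge. One test charge is added at each dyadic scale, and their total size stays of order $\hbar$.

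In the third part we compare the resolvent of the Liouville operator with that of $h$. The fluctuations of the potential enter only to second order, which is what prevents a logarithmic loss.

Bounds of the form \eqref{main.global} are the hypothesis on the initial data in the derivation of Hartree--Fock dynamics by Benedikter, Porta and Schlein \cite{BPS}, see also \cite{BJPSS}. Those data are meant to model the equilibrium of a trapped interacting gas. A time dependent local version is assumed for extended gases in \cite{FPS}. Fournais and Mikkelsen \cite{FM} proved the bounds for spectral projections of Schr\"odinger operators with smooth potentials, as a step towards the interacting problem. C\'ardenas and Lafleche \cite{CL} treated non-smooth potentials and Hartree minimisers, and thermal states of harmonic oscillators are studied in \cite{CLLS}. All these results concern functions of a one-particle operator.

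For the many-body problem with $L$ bounded, convergence to Thomas--Fermi theory is proved in \cite{LS,FLS,LMT}, and $L^p$ estimates for molecular densities are given in \cite{Iv}. The result closest to ours is due to C\'ardenas \cite{Ca}. For approximate ground states of a trapped Coulomb gas he bounds the trace distance from $\gamma$ to the Hartree minimiser by $CN\hbar^{1/42}|\log\hbar|^{1/4}$. For large $L$, energy estimates such as \cite{GS} have errors proportional to the volume, and so control only spatial averages. We are not aware of earlier optimal commutator bounds for exact states of an inhomogeneous interacting gas, even for bounded $L$.

Several tools are borrowed. The representation in Section~\ref{sec.rep} is the Lehmann representation, and related rigorous uses of anticommutators appear in \cite{Ha,La}. Lemma~\ref{energy} is in the spirit of the correlation inequalities for equilibrium states \cite{FV}, and it uses Onsager's smearing of charges \cite{LSe}. Local laws for classical Coulomb gases are also proved by induction on scales \cite{AS}, with a different induction step. The double commutator in Lemma~\ref{onebody} is the idea of \cite{FM}.

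\section{Preliminaries}

\subsection{Assumptions and notation}

Assumption~\ref{ass} is in force from now on and $\hbar$ is small. Constants $c,C$ are independent of $\hbar$, $T$ and $L$. We put $\jb{s}=(1+|s|^2)^{1/2}$, $w(x)=|x|^{-1}$ and $q=e^{-2d}$. Since $U+C_0$ is non-negative and has bounded second derivatives,
\begin{equation}\label{Ufacts}
|\nabla U|^2\le C(U+C_0)\le C\jb{d}^2 .
\end{equation}
It follows that $n_T(U+t)$, $|n_T'(U+t)|$ and $|\nabla n_T(U)|$ are bounded by $Cq$ for $|t|\le1$. Also $-n_T'(U+t)\ge c$ in $\Omega$ for $|t|\le1/(2C_0)$. By condition $4)$ we have $|\{d\le r\}|\le Cr^3|\Omega|$ for $r\ge1$.

Let $u_m$ be an orthonormal basis of eigenfunctions of $h$, with eigenvalues $e_m$. We set
\[
\Lambda=(h+C_0+1)^{1/2}\quad\text{and}\quad\Pi_l=\one_{(l\hbar,(l+1)\hbar]}(h),\quad l\in\Z .
\]

Fix a smooth radial probability density supported in the unit ball, and let $\zeta$ be its rescaling to $B(0,\hbar)$. Let $\theta_y(x)=ce^{-\jb{x-y}}$ be normalised to have integral one. This measure satisfies a Poincar\'e inequality. We use two kinds of weights $\theta$, each with a volume $v$:
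\[
\text{local case: }\theta=\theta_y,\ v=1;\qquad\text{global case: }\theta=1,\ v=|\Omega| .
\]
In both cases $\psi=(\zeta*\theta)^{1/2}$ and $\Theta=\int\theta q$. Then $\Theta\le Cv$, $|\psi^2-\theta|\le C\hbar\theta$, $|\nabla\psi|\le\psi$ and $|\Delta\psi|\le C\psi$.

The multiscale argument requires test charges. For a real function $\nu$ with $|\nu|\le\hbar q$, let $\cH_\nu$ be the operator \eqref{ham} with $V$ replaced by $V+w*\nu$. We define
\[
b=n_T(U)-\nu\quad\text{and}\quad\Phi=w*(\hat\rho-b).
\]
Then $V+w*\nu=U-w*b$, and $\Phi(x)$ is the deviation of the total potential from $U(x)$. It is a multiplication operator in Fock space. We write $\bar\Phi=\E\Phi$, and similarly for other random potentials.

\subsection{A representation of the density matrix}\label{sec.rep}

The operator $\cH_\nu$ has compact resolvent. By Hardy's inequality its domain in each $n$-particle space is that of $\sum_ih_{X_i}$, with relative bounds polynomial in $n$. Let $\Gamma$ be a state which commutes with $\cH_\nu$ and $\cN$ and in which these operators have finite moments of all orders. Then $\Tr[\Lambda^2\gamma\Lambda^2]$ and $\int\E[a_x^*\Phi(x)^2a_x]dx$ are finite, which justifies the manipulations of traces below.

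Let $\Psi_\alpha$ be a joint eigenbasis of $\cH_\nu$, $\cN$ and $\Gamma$, with eigenvalues $E_\alpha$, $N_\alpha$ and $p_\alpha$. Consider the space $\ell^2$ over all pairs $(\alpha,\beta)$ with $N_\alpha=N_\beta+1$ and $p_\alpha+p_\beta>0$. In it we define the multiplication operators
\[
\cL=E_\alpha-E_\beta\quad\text{and}\quad F=\frac{p_\alpha}{p_\alpha+p_\beta}.
\]
For an operator $A$ which adds one particle, let $\widehat A(\alpha,\beta)=\sqrt{p_\alpha+p_\beta}\,\scp{\Psi_\alpha}{A\Psi_\beta}$. Then
\begin{equation}\label{hat}
\scp{\widehat A}{\widehat B}=\E[A^*B+BA^*]\quad\text{and}\quad\scp{\widehat A}{F\widehat B}=\E[BA^*].
\end{equation}
Hence $Ju=\widehat{a^*(u)}$ defines an isometry from $L^2(\R^3)$ to $\ell^2$, and
\begin{equation}\label{rep}
\gamma=J^*FJ .
\end{equation}

\begin{assumption}\label{state}
The state $\Gamma$ is as above. If $T>0$, then $F=f_T(\cL)$. If $T=0$, then $\one_{(-\infty,-K\hbar)}(\cL)\le F\le\one_{(-\infty,K\hbar]}(\cL)$ for some $K\ge0$.
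\end{assumption}

Equilibrium states of $\cH_\nu$ satisfy this with $K=0$. Positive $K$ is needed only for Corollary~\ref{cor}, and the constants are then allowed to depend on $K$.

\begin{lemma}\label{Rlemma}
Let $\cR=\cL J-Jh$ on $\mathcal D(h)$, and let $\cX$ be the operator with kernel $\hbar^3w(x-y)\gamma(x,y)$. Then $\cX\ge0$ and
\begin{gather}
J^*\cR=\bar\Phi-\cX,\qquad\scp{Ju}{F\cR u}=\int u(x)\,\E[a_x^*\Phi(x)a(u)]\,dx,\label{R1}\\
\begin{split}
\norm{\cR u}^2=\int|u|^2\,\E\Phi^2\,dx&-2\hbar^3\Real\iint\overline{u(x)}u(y)w(x-y)\,\E[\Phi(x)a_y^*a_x]\,dxdy\\
&+\hbar^6\iint\overline{u(x)}u(y)w(x-y)^2\gamma(x,y)\,dxdy .
\end{split}\label{R2}
\end{gather}
\end{lemma}

\begin{proof}
We have $\cX\ge0$ because $\gamma\ge0$ and $w$ has a positive Fourier transform. Next, $[\cH_\nu,a^*(u)]=a^*(hu)+B$ with $B=\int u(y)a_y^*\Phi(y)\,dy$, so $\cR u=\widehat B$. With $g=\hbar^3w(x-y)$ we have $a_y^*\Phi(x)=(\Phi(x)-g)a_y^*$. Therefore
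\begin{align*}
a_xa_y^*\Phi(y)+a_y^*\Phi(y)a_x&=\delta(x-y)\Phi(x)-g\,a_y^*a_x,\\
\Phi(x)a_xa_y^*\Phi(y)&=\delta(x-y)\Phi(x)^2-\Phi(x)a_y^*a_x\Phi(y),\\
a_y^*\Phi(y)\Phi(x)a_x&=(\Phi(x)-g)\,a_y^*a_x\,(\Phi(y)-g).
\end{align*}
Inserting these in \eqref{hat} gives the claims.
\end{proof}

\subsection{Pointwise Weyl asymptotics}

We need the sharp Weyl law pointwise, uniformly in $L$ and including the turning points. The proof is in Appendix~\ref{app}.

\begin{prop}\label{weyl}
There is $c_0>0$ such that, with $\Xi=\min\{1,e^{E+C_0-c_0d(x)^2}\}$, we have for all $E\in\R$ and $x\in\R^3$
\begin{align*}
\hbar^3\one_{(-\infty,E]}(h)(x,x)&\le C\jb{E}^{3/2}\,\Xi,\\
\big|\hbar^3\one_{(-\infty,E]}(h)(x,x)-n_0(U(x)-E)\big|&\le C\hbar\jb{E}^{C}\,\Xi .
\end{align*}
\end{prop}

The function $f_T$ is the average of the functions $\one_{(-\infty,E]}$ with respect to the probability measure $-df_T(E)$. Hence $\rho_t(x)=\hbar^3f_T(h+t)(x,x)$ satisfies
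\begin{equation}\label{weylT}
|\rho_t-n_T(U+t)|\le C\hbar q\quad\text{for }|t|\le1 .
\end{equation}
The proposition also gives
\begin{equation}\label{window}
\Pi_l(x,x)\le C\hbar^{-2}\jb{l\hbar}^C\jb{d(x)}^{-8}\quad\text{and}\quad\Tr[\psi^2\one_{(-\infty,E]}(h)]\le C\hbar^{-3}\jb{E}^3v .
\end{equation}
For bounded $l\hbar$ the factor $\jb{d}^{-8}$ can be replaced by $q$.

\subsection{Trace norm estimates for the Thomas--Fermi operator}

We write $\ad(A)=[h,A]$.

\begin{lemma}\label{onebody}
Let $A$ be a multiplication operator or $A=Q_j$, and suppose that $\norm{\ad^k(A)\Lambda^{-2}}\le C\hbar^k$ for $k=0,1,2$, and likewise for $A^*$. Then
\[
\norm{\psi[f_T(h),A]\psi}_1\le C\hbar^{-2}v .
\]
\end{lemma}

The hypothesis holds for $A=Q_j$ and for functions which are bounded together with their derivatives up to order four. Indeed $Q_j\Lambda^{-1}$ and $|\nabla U|\Lambda^{-1}$ are bounded by \eqref{Ufacts}, and $\Lambda^4\ge\hbar^4\Delta^2-C$ since $\Delta U$ is bounded.

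\begin{proof}
It suffices to treat $P=\one_{(-\infty,E]}(h)$ with a constant $C\jb{E}^C$. We have $[P,A]=PAP^\perp-P^\perp AP$, and by taking adjoints it is enough to consider the second term. Let $h_E=|h-E|+\hbar$ and $A_2=(\ad+2\hbar)^2A$. Comparing matrix elements in the basis $u_m$ shows that
\[
P^\perp AP=\int_0^\infty s\,e^{-sh_E}P^\perp A_2P\,e^{-sh_E}\,ds .
\]
Here $\norm{A_2P}\le C\hbar^2\jb{E}$. By \eqref{window},
\[
\norm{\psi e^{-sh_E}}_2^2\le C\jb{E}^C\hbar^{-3}v\begin{cases}s^{-3},&s\le1,\\ s^{-1}e^{-s\hbar},&s\ge1,\end{cases}
\]
and $\norm{\psi P}_2^2\le C\jb{E}^3\hbar^{-3}v$. The Cauchy--Schwarz inequality now gives
\[
\norm{\psi P^\perp AP\psi}_1\le C\jb{E}^C\hbar^{-1}v\Big(\int_0^1s^{-1/2}ds+\int_1^\infty e^{-s\hbar}ds\Big)\le C\jb{E}^C\hbar^{-2}v.\qedhere
\]
\end{proof}

\section{Local law for the potential}

In this section $|\nu|\le\hbar q$ and $\Gamma$ satisfies Assumption~\ref{state}.

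\subsection{Auxiliary bounds}

We first smear the charges. By Newton's theorem $w_s=w-\zeta*w$ satisfies $0\le w_s\le w\one_{B(0,\hbar)}$, and similarly with $\zeta*\zeta$ and $2\hbar$. Let $\Phi^{(i)}$ be the potential $\Phi$ with particle $i$ omitted. Since $b$ is bounded and $\hbar^3(\zeta*\zeta*w)(0)\le C\hbar^2$, there is a constant $\kappa>0$ such that
\[
\phi=\zeta*\Phi-\kappa\hbar^2
\]
satisfies, for every configuration,
\begin{gather}
\Phi^{(i)}(X_i)\ge(\zeta*\phi)(X_i)+\hbar^2,\qquad|\Phi-\phi|\le C\hbar^2+w_s*\hat\rho,\label{onsager}\\
-\Delta\phi=4\pi\,\zeta*(\hat\rho-b).\label{poisson}
\end{gather}
Convolving \eqref{poisson} with a cut-off function which equals one on $B(0,3\hbar)$ gives
\begin{equation}\label{micro}
\tilde\rho:=\hbar^{-3}\one_{B(0,2\hbar)}*\hat\rho\le Cq+C\hbar^{-4}\one_{B(0,4\hbar)}*|\nabla\phi| .
\end{equation}

For $|t|\le1$ we define
\[
\cE_t=\sum_m\big\langle J\psi u_m,(e_m+t-\cL)\big(F-f_T(e_m+t)\big)J\psi u_m\big\rangle .
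\]
This quantity plays the role of a local free energy of $\Gamma$ relative to $f_T(h+t)$.

\begin{lemma}\label{energy}
In both the local and the global case we have $\cE_t\ge-C\hbar^{-1}\Theta$, and for $E\ge1$
\begin{equation}\label{tail}
\Tr[h\one_{(E,\infty)}(h)\psi\gamma\psi]\le2\cE_0+C\big(\hbar^{-1}+\hbar^{-3}e^{-E/4}\big)v .
\end{equation}
Moreover
\begin{equation}\label{basic}
\hbar^3\cE_t+\E\int\psi^2(\zeta*\phi)\,d\hat\rho-\int\psi^2\rho_t\bar\phi\le t\int\psi^2(\rho-\rho_t)+C\hbar^2\int\theta q\,(1+|\nabla\bar\phi|).
\end{equation}
\end{lemma}

\begin{proof}
Consider the multiplication operator $(e-\cL)(F-f_T(e))$. For $T>0$ it is non-negative, since $f_T$ is decreasing. For $T=0$ it is at least $-K\hbar\one_{\{|e|\le K\hbar\}}$. For $e\ge1$ it is in both cases at least $\frac e2(F-\exp(-e/2))$, as one sees by treating $\cL\le e/2$ and $\cL>e/2$ separately. Together with \eqref{rep} and \eqref{window} this gives the first two claims.

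For \eqref{basic} we expand the product and use $\cL J=Jh+\cR$. By \eqref{R1} and the IMS formula $\frac12(h\psi^2+\psi^2h)=\psi h\psi-\hbar^2|\nabla\psi|^2$,
\begin{align*}
\sum_m\scp{J\psi u_m}{(e_m-\cL)FJ\psi u_m}&=\hbar^2\Tr[|\nabla\psi|^2\gamma]-\E\sum_i\psi(X_i)^2\Phi^{(i)}(X_i),\\
\scp{J\psi u_m}{(\cL-e_m)J\psi u_m}&=\big\langle u_m,\big(\hbar^2|\nabla\psi|^2+\psi^2\bar\Phi-\psi\cX\psi\big)u_m\big\rangle .
\end{align*}
We drop $\cX\ge0$ and use $|\nabla\psi|\le\psi$ and the first bound in \eqref{onsager}. This gives
\[
\hbar^3\cE_t+\E\int\psi^2(\zeta*\phi)\,d\hat\rho-\int\psi^2\rho_t\bar\Phi\le t\int\psi^2(\rho-\rho_t)+\hbar^2\int\psi^2\rho_t .
\]
We have $\rho_t\le Cq$ and $\int w_s\le C\hbar^2$. So by \eqref{onsager}, replacing $\bar\Phi$ by $\bar\phi$ costs at most $C\hbar^2\int\theta q(1+\rho)$. Finally $|\nabla(\theta q)|\le C\theta q$, and \eqref{poisson} yields
\[
\int\theta q\rho\le C\int\theta q\,(\zeta*\rho)\le C\int\theta q\,(1+|\nabla\bar\phi|).\qedhere
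\]
\end{proof}

\subsection{Local law with a size dependent constant}

We set
\[
M(y)=\E\int\theta_y\phi^2,\qquad D(y)=\E\int\theta_y|\nabla\phi|^2,\qquad\Sigma=\sup_yM(y).
\]
The function $M$ is smooth and $|\Delta M|\le CM$. By dominated convergence $M(y)\to\kappa^2\hbar^4$ as $|y|\to\infty$, so $\Sigma$ is finite.

\begin{lemma}\label{diffineq}
With $\varepsilon=C\hbar(\hbar+\Sigma^{1/2})$ we have for all $y$
\begin{align}
\Delta M(y)&\ge D(y)+\hbar\int\theta_yq|\bar\phi|-C\hbar^2,\label{inner}\\
\Delta M(y)&\ge-\varepsilon e^{-d(y)/4}.\label{outer}
\end{align}
In the local case both $D(y)$ and $\hbar^3\cE_0$ are at most $C(\Sigma+\hbar^2)$.
\end{lemma}

\begin{proof}
We evaluate the terms of \eqref{basic} for $\theta=\theta_y$. The difference $\zeta*(\theta\phi)-\psi^2(\zeta*\phi)$ at a point $z$ is the covariance of $\theta$ and $\phi$ under the measure $\zeta(z-\cdot)$. By the Poincar\'e inequality in $L^1(B(z,\hbar))$ it is bounded by $C\hbar^{-1}\theta(z)\int_{B(z,\hbar)}|\nabla\phi|$. Using \eqref{micro} we get
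\[
\E\Big|\int\psi^2(\zeta*\phi)\,d\hat\rho-\int\theta\phi\,(\zeta*\hat\rho)\Big|\le C\hbar^2\,\E\int\theta|\nabla\phi|\tilde\rho\le C\hbar^2\Theta+C\hbar D .
\]
By \eqref{poisson} and integration by parts,
\[
\E\int\theta\phi\,(\zeta*\hat\rho)=\int\theta\bar\phi\,(\zeta*b)+\frac{2D-\Delta M}{8\pi},\qquad\Big|\int\psi^2\rho-\int\theta\,(\zeta*b)\Big|\le CD^{1/2}.
\]
By \eqref{weylT}, $\theta(\zeta*b)-\psi^2\rho_t=\theta\,(n_T(U)-n_T(U+t))+\mathcal O(\hbar\theta q)$. Thus \eqref{basic} becomes
\begin{multline}\label{master}
\hbar^3\cE_t+\frac{2D-\Delta M}{8\pi}+\int\theta\,\big(n_T(U)-n_T(U+t)\big)\bar\phi\\
\le C\hbar\int\theta q|\bar\phi|+C\hbar^2\Theta+C\hbar D+C|t|\big(D^{1/2}+\hbar+|t|\big).
\end{multline}
Take first $t=0$. We have $\int\theta q|\bar\phi|\le(\Theta\Sigma)^{1/2}$, $\Theta\le Ce^{-d(y)/2}$ and $\hbar^3\cE_t\ge-C\hbar^2\Theta$. This proves \eqref{outer} and, as $|\Delta M|\le C\Sigma$, the last claim.

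For \eqref{inner} let $\phi_0=\int\theta\bar\phi$. Then $\int\theta|\bar\phi-\phi_0|\le CD^{1/2}$. Condition $4)$ with $R=1$ gives $q(x)\le C\int_\Omega e^{-2|x-z|}dz$. Since $\theta(x)\le e^{|x-z|}\theta(z)$, it follows that $\Theta\le C\int_\Omega\theta$. Choose $t=\pm A\hbar$ with the sign of $\phi_0$. The quotient $(n_T(U)-n_T(U+t))/t$ lies between $c\one_\Omega$ and $C$. So the integral on the left of \eqref{master} is at least
\[
cA\hbar\,\Theta|\phi_0|-CA\hbar D^{1/2}\ge cA\hbar\int\theta q|\bar\phi|-C'A\hbar D^{1/2}.
\]
The constants here and in \eqref{master} do not depend on $A$. We fix $A$ large and absorb the terms $\hbar D^{1/2}$ and $\hbar D$ to obtain \eqref{inner}.
\end{proof}

\begin{prop}\label{crude}
We have $\Sigma\le CL^2\hbar^2$.
\end{prop}

\begin{proof}
Fix $z\in\Omega$. By Lemma~\ref{diffineq}, $-\Delta M\le C\hbar^2\one_{B(z,2L)}+\varepsilon e^{-|\cdot-z|/8}$. The maximum principle bounds $M-\kappa^2\hbar^4$ by the Newton potential of the right hand side. Hence $\Sigma\le CL^2\hbar^2+C\hbar(\hbar+\Sigma^{1/2})$, which implies the claim.
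\end{proof}

\subsection{Local law with a uniform constant}

We now remove the factor $L^2$. For $z\in\Omega$ and $16\le R\le L$ let $S=\Omega\cap B(z,R)$ and
\[
Y_{z,R}=\frac1{|S|}\int_S\phi\,dx .
\]
The first lemma reduces $\Sigma$ to these averages, and shows that their expectations are screened.

\begin{lemma}\label{reduce}
For $16\le R\le L$ we have
\begin{equation}\label{reduce.eq}
\Sigma\le CR^2\hbar^2+C\sup_{z\in\Omega}\E\,Y_{z,R}^2\quad\text{and}\quad|\E\,Y_{z,R}|\le C\Big(\hbar+\frac{\Sigma}{\hbar R^2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{inner} by a cut-off function on scale $R$ which equals one on $B(z,R)$, and integrate. Since $q=1$ in $\Omega$ we get $\hbar\int_S|\bar\phi|\le C(R^3\hbar^2+R\Sigma)$. This is the second bound.

For the first bound we may assume $\Sigma>\kappa^2\hbar^4$. Then $M+33\varepsilon e^{-d/4}$ attains its maximum at some point $y_0$, and $M(y_0)\ge\Sigma-33\varepsilon$. If $z_0\in\overline\Omega$ is a point nearest to $y_0$, then $M+33\varepsilon e^{-|\cdot-z_0|/4}$ is also maximal at $y_0$. As $\Delta e^{-|x|/4}\ge\frac1{32}e^{-|x|/4}$ for $|x|\ge16$, the bound \eqref{outer} forces $d(y_0)<16$. Choose $z\in\Omega$ with $|z-y_0|<16$. Then $S$ is contained in $B=B(y_0,2R)$.

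The mean of $M$ over $\partial B(y_0,4R)$ exceeds $M(y_0)$ by at most $33\varepsilon$. The Green function of $B(y_0,4R)$ with pole at $y_0$ is at least $c/R$ on $B$. Therefore \eqref{inner} gives
\[
\frac{R^2}{|B|}\int_BD\le C(R^2\hbar^2+\varepsilon).
\]
From $\Delta M\ge-C\hbar^2$ we also have $M(y_0)\le|B|^{-1}\int_BM+CR^2\hbar^2$. Next, for every configuration,
\[
\int_B\int\theta_y\,(\phi-Y_{z,R})^2\,dxdy\le CR^2\int_B\int\theta_y|\nabla\phi|^2\,dxdy .
\]
Indeed, the Poincar\'e inequalities for the measure $\theta_y$ and for the function $y\mapsto\int\theta_y\phi$ on $B$ give this with some constant in place of $Y_{z,R}$. That constant can be replaced by $Y_{z,R}$ because $\int_B\theta_y\,dy\ge c$ on $S$ and $|S|\ge c|B|$. Altogether $\Sigma\le C\E\,Y_{z,R}^2+CR^2\hbar^2+C\varepsilon$, and $\varepsilon$ can be absorbed.
\end{proof}

Let $\nu_0=\zeta*\one_S/|S|$ and $g=w*\nu_0$, and write $Y=Y_{z,R}$. Up to additive constants,
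\[
Y=\int g\,d\hat\rho\quad\text{and}\quad\cH_{\nu\pm\hbar\nu_0}=\cH_\nu\pm\hbar^{-2}Y .
\]
The next lemma bounds the fluctuations of $Y$ by its response to these perturbations.

\begin{lemma}\label{fluct}
Let $\Gamma$ and $\Gamma_\pm$ be equilibrium states of $\cH_\nu$ and $\cH_\nu\pm\hbar^{-2}Y$, and let $\delta=\max_\pm|\Tr[Y\Gamma_\pm]|$. Then
\[
(\E\,Y^2)^{1/2}\le C\Big(\hbar+\delta+\frac{\Sigma}{\hbar R^2}\Big).
\]
\end{lemma}

\begin{proof}
Let $\cF(\Gamma')=\Tr[\cH_\nu\Gamma']+T\Tr[\Gamma'\log\Gamma']$. The variational principles for $\Gamma_\pm$ and for $\Gamma$ give $\cF(\Gamma')\pm\hbar^{-2}\Tr[Y\Gamma']\ge\cF(\Gamma)\pm\hbar^{-2}\Tr[Y\Gamma_\pm]$. Hence
\begin{equation}\label{response}
\hbar^{-2}\big(|\Tr[Y\Gamma']|-\delta\big)\le\cF(\Gamma')-\cF(\Gamma)
\end{equation}
for every state $\Gamma'$ of finite energy. Take $0\le\chi\in C_0^\infty(-1,1)$ with $\sum_{n\in\Z}\chi(\cdot-n)^2=1$. Put $\chi_n=\chi(Y/\hbar-n)$ and $P_n=\E\chi_n^2$. If $P_n>0$, let $\Gamma_n=\chi_n\Gamma\chi_n/P_n$.

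The operator $G_n=\Gamma^{1/2}\chi_n^2\Gamma^{1/2}$ has the same non-zero eigenvalues as $\chi_n\Gamma\chi_n$, and $G_n\le\Gamma$. For $T>0$ the operator monotonicity of the logarithm gives $\Tr[G_n\log G_n]\le\Tr[\chi_n^2\Gamma\log\Gamma]$. For all $T$ we have $\cH_\nu\Gamma+T\Gamma\log\Gamma=\cF(\Gamma)\Gamma$. So the IMS formula yields
\begin{equation}\label{cost}
P_n\big(\cF(\Gamma_n)-\cF(\Gamma)\big)\le\hbar^2\,\E\sum_i|\nabla_{X_i}\chi_n|^2-TP_n\log P_n .
\end{equation}
The first term is at most $C\hbar^3\E[Z\one_{\{|Y/\hbar-n|<1\}}]$, where $Z=\int|\nabla g|^2d\hat\rho$. The second is at most $|n|P_n+e^{-|n|}$. Moreover $|\Tr[Y\Gamma_n]|\ge\hbar(|n|-1)$. We combine \eqref{response} and \eqref{cost}, multiply by $\hbar|n|$ and sum. For the finite number $s^2=\sum_nn^2P_n$ this gives
\[
(1-\hbar)s^2\le(1+\delta/\hbar)s+C\hbar^4(\E Z^2)^{1/2}(1+s)+C .
\]
Thus $(\E\,Y^2)^{1/2}\le\hbar(1+s)\le C\big(\hbar+\delta+\hbar^5(\E Z^2)^{1/2}\big)$.

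Finally $|\nabla g|^2\le C\,\zeta*k$ with $k(x)=(R^2+|x-z|^2)^{-2}$. By \eqref{poisson}, $Z\le C+C\int|\phi||\Delta k|$, and so $(\E Z^2)^{1/2}\le C+CR^{-3}\Sigma^{1/2}$. Since $\Sigma^{1/2}/R\le\hbar+\Sigma/(\hbar R^2)$, the lemma follows.
\end{proof}

\begin{thm}\label{uniform}
For every equilibrium state of $\cH$ we have $\Sigma\le C\hbar^2$.
\end{thm}

\begin{proof}
For $k\ge0$ let $\hbar^2\sigma_k$ be the supremum of $\Sigma$ over all equilibrium states of all operators $\cH_\nu$ with $|\nu|\le(1-2^{-k})\hbar q$. Then $\sigma_k\le\sigma_{k+1}$. Let $R_k=2^kR_0$, where $R_0\ge16$ will be chosen below. By Proposition~\ref{crude},
\begin{equation}\label{start}
\sigma_k\le C_1R_k^2\quad\text{if }R_k\ge L .
\end{equation}
Suppose $R_k<L$, take $\nu$ in the class with index $k$, and let $R=R_k$. The charge $\nu_0$ is supported in $\{d\le\hbar\}$ and bounded by $C_0R_k^{-3}$. So $\nu_0\le2^{-k-1}q$ for large $R_0$, and $\nu\pm\hbar\nu_0$ belongs to the class with index $k+1$. Passing from $\nu$ to $\nu\pm\hbar\nu_0$ changes the definition of $Y_{z,R}$ by the constant $\pm\hbar\int\nu_0g=\mathcal O(\hbar)$. The second bound in \eqref{reduce.eq}, applied to $\Gamma_\pm$, therefore gives $\delta\le C\hbar(1+\sigma_{k+1}/R_k^2)$. Lemma~\ref{fluct} and the first bound in \eqref{reduce.eq} now yield
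\begin{equation}\label{recursion}
\sigma_k\le C_2R_k^2+C_2\big(1+\sigma_{k+1}/R_k^2\big)^2 .
\end{equation}
The constants $C_1$ and $C_2$ do not depend on $R_0$. Let $A=2\max\{C_1,C_2\}$ and require also $R_0\ge1+4A$. If $\sigma_{k+1}\le AR_{k+1}^2$, then \eqref{recursion} gives
\[
\sigma_k\le C_2R_k^2+C_2(1+4A)^2\le AR_k^2 .
\]
By downward induction from \eqref{start} we conclude that $\sigma_0\le AR_0^2$.
\end{proof}

\section{Proof of Theorems~\ref{main} and \ref{locallaw} and Corollary~\ref{cor}}\label{sec.proof}

It remains to pass from the potential to the density matrix.

\begin{prop}\label{compare}
Let $\nu=0$. Suppose that $\Gamma$ satisfies Assumption~\ref{state} and that $\Sigma\le C\hbar^2$. Then $\int_B\E\Phi^2\le C\hbar^2$ for all unit balls $B$, and in both the local and the global case
\begin{equation}\label{compare.eq}
\norm{\Lambda\psi(\gamma-f_T(h))\psi\Lambda}_1\le C\hbar^{-2}v .
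\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: Bounds on unit balls.} Lemma~\ref{diffineq}, \eqref{poisson} and \eqref{micro} give
\begin{equation}\label{unit1}
\int_B\E\big[\phi^2+|\nabla\phi|^2\big]\le C\hbar^2,\qquad\int_B\rho\le C,\qquad\int_B\E\tilde\rho^2\le C .
\end{equation}
We have $w_s*w_s\le C\hbar\one_{B(0,2\hbar)}\le C\hbar^{-2}\one_{B(0,2\hbar)}*\one_{B(0,2\hbar)}$. Hence $\int_B(w_s*\hat\rho)^2\le C\hbar^4\int_{2B}\tilde\rho^2$, and by \eqref{onsager}
\begin{equation}\label{unit2}
\int_B\E(\Phi-\phi)^2\le C\hbar^4,\qquad\int_B\E\Phi^2\le C\hbar^2 .
\end{equation}

\emph{Step 2: High energies.} We claim that $\cE_0\le C\hbar^{-1}v$. In the local case this is part of Lemma~\ref{diffineq}. In the global case the positivity of the Coulomb energy gives
\[
\int(\zeta*\phi)\,d\hat\rho\ge\int\phi\,(\zeta*b)-\kappa\hbar^5\cN .
\]
Since $|\zeta*b-\rho_0|\le C\hbar q$, we get $\cE_0\le C\hbar^{-1}v+\kappa\hbar^2\Tr\gamma$ from \eqref{basic} and \eqref{unit1}. By \eqref{tail} with $E=1$ we also have $\Tr\gamma\le C\hbar^{-3}v+2\cE_0$, and the claim follows.

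Let $E_0=8\log(1/\hbar)$, $P=\one_{(-\infty,E_0]}(h)$ and $A=\Lambda\psi\gamma\psi\Lambda\ge0$. From \eqref{tail} with $E=1$ and $E=E_0$ we get $\Tr A\le C\hbar^{-3}v$ and $\Tr[P^\perp A]\le C\hbar^{-1}v$. Therefore
\[
\norm{A-PAP}_1\le2(\Tr A)^{1/2}(\Tr[P^\perp A])^{1/2}\le C\hbar^{-2}v .
\]
The same holds with $f_T(h)$ in place of $\gamma$. Indeed, \eqref{tail} is also valid for $J=1$, $\cL=h$, $F=f_T(h)$, and in that case $\cE_0=2\hbar^2\Tr[|\nabla\psi|^2f_T(h)]\le C\hbar^{-1}v$. So it suffices to prove \eqref{compare.eq} with $\Lambda$ replaced by the finite rank operator $\Lambda_0=\Lambda P$.

\emph{Step 3: Hilbert--Schmidt bounds.} We say that an operator $Z$ has \emph{size} $\epsilon$ if
\[
\norm{Z\Pi_l}_2^2\le C\epsilon^2\hbar^{-2}\jb{l\hbar}^Cv\quad\text{for all }l .
\]
By \eqref{window}, $\psi$ has size $1$. So has $\psi Q_j$, since $\norm{\psi Q_ju_m}^2\le C\jb{e_m}\norm{\psi u_m}^2$ by the IMS formula. Hence $[h,\psi]$ has size $\hbar$. By \eqref{window}, \eqref{unit1} and \eqref{unit2}, the functions $\psi\bar\phi$, $\psi|\nabla\bar\phi|$ and $\psi|\bar\Phi-\bar\phi|^{1/2}$ have size $\hbar$. We claim that
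\begin{equation}\label{sizes}
\cR\psi\text{ has size }\hbar\quad\text{and}\quad\cX^{1/2}\psi\text{ has size }\hbar^{3/4}.
\end{equation}
Let $\omega=\psi\Pi_l\psi$, $m_l=C\hbar^{-2}\jb{l\hbar}^C$ and $r=\psi\jb{d}^{-4}$. The suprema of $r$ over the cubes of a unit lattice sum to at most $Cv$. We have $\omega(x,x)\le m_lr(x)^2$ and $0\le\omega\le m_l$. Thus $\omega(\cdot,x)$ is bounded by $Cm_lr(x)$ in both $L^\infty$ and $L^2$, and $k_x=w(x-\cdot)\omega(\cdot,x)$ satisfies $\norm{a^*(k_x)}=\norm{k_x}_{L^2}\le Cm_lr(x)$. It follows that
\[
\Tr[\cX\omega]=\hbar^3\int\E[a^*(k_x)a_x]\,dx\le Cm_l\hbar^{3/2}\int r\rho^{1/2}\le Cm_l\hbar^{3/2}v .
\]
Now sum \eqref{R2} over the functions $u=\psi u_m$ with $u_m$ in the range of $\Pi_l$. The first term contributes at most $Cm_l\hbar^2v$. The second contributes at most
\[
2\hbar^3\int\big|\E[\Phi(x)a^*(k_x)a_x]\big|\,dx\le Cm_l\hbar^{3/2}\int r\,(\E\Phi^2)^{1/2}\rho^{1/2}\le Cm_l\hbar^{5/2}v .
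\]
For the third we use $2|\gamma(x,y)|\le\gamma(x,x)+\gamma(y,y)$ when $|x-y|\le1$, and $\int|\gamma(x,y)|^2dy\le\gamma(x,x)$ otherwise. This gives $\int_B\int w(x-y)^2|\gamma(x,y)|\,dydx\le C\hbar^{-3}$, so the third term contributes at most $Cm_l\hbar^3v$. This proves \eqref{sizes}.

Let $G=G(z)=(h-z)^{-1}$ with $|\operatorname{Im}z|\ge\hbar$. If $Z$ has size $\epsilon$, summation over $l$ gives
\begin{equation}\label{HS}
\norm{ZG\Lambda_0}_2^2\le C\epsilon^2\hbar^{-3}v\,I(z),\qquad I(z)=\int_{-C_0-1}^{E_0+1}\frac{\jb{s}^C}{|s-z|^2}\,ds .
\end{equation}
We note that $I(E+i\hbar)\le C\jb{E}^C/\hbar$ and $I(i\eta)\le C(|\eta|\jb{\eta})^{-1}+CE_0^C\jb{\eta}^{-2}$.

\emph{Step 4: Comparison of resolvents.} Let $\cG=(\cL-z)^{-1}$, $Z_0=[h,\psi]$ and
\[
Z_1=\cL J\psi-J\psi h=\cR\psi+JZ_0 .
\]
Both $Z_0$ and $Z_1$ have size $\hbar$, and
\begin{equation}\label{res1}
\cG J\psi=J\psi G-\cG Z_1G .
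\end{equation}
Using this identity, and its adjoint at $\bar z$, we get
\[
\psi J^*\cG J\psi=\psi^2G-G\psi J^*Z_1G+GZ_1^*\cG Z_1G .
\]
We subtract the corresponding identity for $J=1$ and $\cL=h$. By \eqref{R1},
\begin{equation}\label{res2}
\psi(J^*\cG J-G)\psi=-G\psi(\bar\Phi-\cX)\psi G+G\big(Z_1^*\cG Z_1-Z_0^*GZ_0\big)G .
\end{equation}
Put $W=\psi^2\bar\phi$. Then $GWG=G^2W+G^2[h,W]G$. The commutator $[h,W]=-i\hbar(Q\cdot\nabla W+\nabla W\cdot Q)$ is a finite sum of products $Z^*Z'$ of operators of size $\hbar$. So \eqref{res2} and \eqref{HS} give, for $z=i\eta$,
\begin{equation}\label{res3}
\big\lVert\Lambda_0\big(\psi(J^*\cG J-G)\psi+G^2W\big)\Lambda_0\big\rVert_1\le C\hbar^{-3}v\,I(i\eta)\Big(\hbar^{3/2}+\frac{\hbar^2}{|\eta|}\Big).
\end{equation}

Let $\tau=\max\{T,\hbar\}$ and $\eta_n=(2n+1)\pi\tau$. With symmetric summation, which converges boundedly,
\[
f_\tau(s)=\frac12-\tau\sum_{n\in\Z}\frac1{s-i\eta_n},\qquad f_\tau'(s)=\tau\sum_{n\in\Z}\frac1{(s-i\eta_n)^2}.
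\]
We have $\tau\sum_nI(i\eta_n)\le CE_0^C$ and $\tau\sum_nI(i\eta_n)/|\eta_n|\le C/\hbar$. Summing \eqref{res3} we obtain
\begin{equation}\label{summed}
\big\lVert\Lambda_0\big(\psi(J^*f_\tau(\cL)J-f_\tau(h))\psi-f_\tau'(h)W\big)\Lambda_0\big\rVert_1\le C\hbar^{-2}v .
\end{equation}

To estimate the term with $W$, take $z=l\hbar+i\hbar$ and write
\[
\Pi_lW=\Pi_l\big((h-z)W-[h,W]\big)G(z).
\]
Here $\norm{\Pi_l(h-z)}\le2\hbar$, and $\hbar W$ is also a product of two operators of size $\hbar$. By \eqref{HS}, $\norm{\Pi_lW\Lambda_0}_1\le C\hbar^{-1}\jb{l\hbar}^Cv$. Since $\hbar\le\tau\le1$,
\begin{equation}\label{Wterm}
\norm{\Lambda_0f_\tau'(h)W\Lambda_0}_1\le C\hbar^{-1}v\sum_l\tau^{-1}e^{-|l|\hbar/\tau}\jb{l\hbar}^C\le C\hbar^{-2}v .
\end{equation}

If $T\ge\hbar$, then \eqref{rep}, \eqref{summed} and \eqref{Wterm} complete the proof. If $T<\hbar$, Assumption~\ref{state} gives $|F-f_\hbar(\cL)|\le C\hbar^2(\cL^2+\hbar^2)^{-1}$. By \eqref{res1} and \eqref{HS} with $z=i\hbar$,
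\[
\norm{\Lambda_0\psi J^*(F-f_\hbar(\cL))J\psi\Lambda_0}_1\le C\hbar^2\norm{\psi G\Lambda_0}_2^2+C\norm{Z_1G\Lambda_0}_2^2\le C\hbar^{-2}v .
\]
Likewise $\norm{\Lambda_0\psi(f_T(h)-f_\hbar(h))\psi\Lambda_0}_1\le C\hbar^{-2}v$. This settles the remaining case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{locallaw}]
By Theorem~\ref{uniform} we may apply Proposition~\ref{compare}. For $\nu=0$ we have $\Phi=V+w*\hat\rho-U$, which gives the first bound in \eqref{law.pot}. In the local case $\psi\ge c$ on $B(y,1)$, so \eqref{compare.eq} implies both bounds in \eqref{law.gamma}. The trace norm of an operator dominates the $L^1$ norm of its density. Hence the remaining claims follow from \eqref{law.gamma}, \eqref{weylT} and $c\one_\Omega\le n_T(U)\le Cq$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $A=Q_j$, or $A=e^{i\scp{\xi}{x}}$ with $|\xi|\le1$. Then $A\Lambda^{-1}$ and $\Lambda^{-1}A$ are bounded. The global cases of \eqref{compare.eq} and Lemma~\ref{onebody} give
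\begin{equation}\label{final}
\norm{[\gamma,A]}_1\le\norm{[f_T(h),A]}_1+C\norm{\Lambda(\gamma-f_T(h))\Lambda}_1\le C\hbar^{-2}|\Omega|\le C\hbar\Tr\gamma .
\end{equation}
For larger $\xi$ we use $\norm{[\gamma,A^n]}_1\le n\norm{[\gamma,A]}_1$, valid for unitary $A$. This proves \eqref{main.global}.

For \eqref{main.local} let $B=B(y,1)$ and use the local weight. We have $\one_B[\gamma,x_j]\one_B=\one_B[\gamma,A]\one_B$, where $A$ is $x_j-y_j$ times a fixed cut-off function centred at $y$ and equal to one on $B$. For this $A$ and for $A=Q_j$ the operator $\one_BA\psi^{-1}\Lambda^{-1}$ is bounded uniformly in $y$. The argument in \eqref{final} then applies with $v=1$.
\end{proof}

\begin{remark}\label{optimal}
By Step 2 above, $\Tr[Q^2\gamma]\le C\Tr\gamma$. So there is a constant $p_0$ such that at least $3/4$ of the trace of $\gamma$ is carried by momenta $|Q|\le p_0$. If $n\hbar|\xi|>2p_0$, conjugation by $e^{in\scp{\xi}{x}}$ leaves at most $1/4$ of the trace there, and so $n\norm{[\gamma,e^{i\scp{\xi}{x}}]}_1\ge\frac12\Tr\gamma$. Consequently
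\[
\norm{[\gamma,e^{i\scp{\xi}{x}}]}_1\ge c|\xi|\hbar\Tr\gamma\quad\text{for }|\xi|\le\hbar^{-1}.
\]
For $1\le|\xi|\le\hbar^{-1}$ the first bound in \eqref{main.global} is therefore of the exact order, for every equilibrium state.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor}]
For each $\mu$ the strictly convex Thomas--Fermi functional with potential $V_0-\mu$ has a unique minimiser $\varrho_\mu$. It satisfies $\varrho_\mu=n_0(U_\mu)$ with $U_\mu=V_0-\mu+w*\varrho_\mu$, and $\int\varrho_{\mu_0}=1$ for some $\mu_0$, see \cite{LS,FLS}. As $U_\mu\ge V_0-\mu$, the function $\varrho_\mu$ is bounded and compactly supported. Hence $w*\varrho_\mu\in C^{1,1/2}$, then $\varrho_\mu\in C^{1,1/2}$, and then $w*\varrho_\mu\in C^{3,1/2}$, locally uniformly in $\mu$.

Let $\mu<\mu'$. The difference
\begin{equation}\label{TFdiff}
U_\mu-U_{\mu'}=\mu'-\mu-w*(\varrho_{\mu'}-\varrho_\mu)
\end{equation}
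is positive at infinity and superharmonic where it is negative. So it is non-negative, $\varrho_{\mu'}\ge\varrho_\mu$, and $U_\mu-U_{\mu'}\le\mu'-\mu$. Thus Assumption~\ref{ass} holds for all $\mu$ near $\mu_0$, with one small ball $\Omega$ and one constant $C_0$. In $\Omega$ we have $U_\mu-U_{\mu'}\le C(\varrho_{\mu'}-\varrho_\mu)$. Integrating \eqref{TFdiff} over $\Omega$ gives
\begin{equation}\label{mass}
\int\varrho_{\mu'}-\int\varrho_\mu\ge c(\mu'-\mu)\quad\text{for }\mu<\mu'\text{ near }\mu_0 .
\end{equation}
Since $L$ is fixed, Propositions~\ref{crude} and \ref{compare} show that \eqref{compare.eq} holds for every state satisfying Assumption~\ref{state}.

Let $E(n)$ be the lowest $n$-particle eigenvalue of \eqref{ham} with $V=V_0-\mu_0$. Let $n_*$ minimise $E(n)+K\hbar|n-N|$. Suppose $n_*>N$. Then $E(n)+K\hbar n$ is no smaller at $n_*\pm1$ than at $n_*$. So an $n_*$-particle ground state satisfies Assumption~\ref{state} for the potential $V_0-(\mu_0-K\hbar)$, with $0$ in place of $K$. By \eqref{compare.eq}, \eqref{weylT} and \eqref{mass},
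\[
1<\hbar^3n_*\le\int\varrho_{\mu_0-K\hbar}+C\hbar\le1-cK\hbar+C\hbar,
\]
where $c$ and $C$ do not depend on $K$. This is impossible if we fix $K>C/c$. The case $n_*<N$ is excluded in the same way.

Hence $n_*=N$, and $E(N\pm1)\ge E(N)-K\hbar$. Every $N$-particle ground state therefore satisfies Assumption~\ref{state} for $V_0-\mu_0$ with this $K$, and
\[
\norm{\Lambda(\gamma-\one_{(-\infty,0]}(h))\Lambda}_1\le C\hbar^{-2}=CN\hbar .
\]
Now $x_j\Lambda^{-1}$ is bounded, $\ad(x_j)=-2i\hbar Q_j$ and $\ad^2(x_j)=2\hbar^2\partial_jU$. So Lemma~\ref{onebody} and \eqref{final} apply to $A=x_j$ as well as to $A=Q_j$. As in \cite{FM}, Duhamel's formula gives $\norm{[\gamma,e^{i\scp{\xi}{x}}]}_1\le\sum_j|\xi_j|\norm{[\gamma,x_j]}_1$, which is the last claim.
\end{proof}

\appendix
\section{Pointwise spectral estimates}\label{app}

Here we prove Proposition~\ref{weyl}. We use the following theorem of Fujiwara \cite{Fu}, which is restated in \cite[Section 2]{Ja}. Let $W\in C^\infty(\R^3)$ be real with $|\partial^\alpha W|\le C_\alpha$ for all $|\alpha|\ge2$. There are $t_0,C>0$, depending only on the numbers $C_\alpha$, such that for $0<|t|<t_0$ the operator $e^{-it(-\Delta+W)}$ has the kernel
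\[
(4\pi it)^{-3/2}a(t,x,y)e^{iS(t,x,y)},\qquad|a-1|\le Ct^2 .
\]
Here $S$ is the action $\int_0^t(\frac14|\dot z|^2-W(z))\,ds$ of the unique classical path from $y$ to $x$.

For small $t>0$ the action is strictly convex on paths with fixed end points, so $S$ is its minimum. Taylor's formula and the Poincar\'e inequality on $[0,t]$ then give
\begin{equation}\label{action}
|S(t,x,x)+tW(x)|\le C|t|^3|\nabla W(x)|^2 .
\end{equation}
The same holds for negative $t$ by time reversal.

\begin{proof}[Proof of Proposition~\ref{weyl}]
Let $P=\one_{(-\infty,E]}(h)$. We have $P(x,x)\le e^{sE}e^{-sh}(x,x)$ for all $s>0$. The Feynman--Kac formula with $s=1/\jb{E}$ gives $P(x,x)\le C\hbar^{-3}\jb{E}^{3/2}$. For $s=1/\hbar$ the Brownian bridge leaves $B(x,d(x)/2)$ with probability at most $Ce^{-cd(x)^2/\hbar}$. Hence, for some $c_0\le1/C_0$,
\[
P(x,x)\le C\hbar^{-3/2}e^{(E+C_0-c_0d(x)^2)/\hbar}.
\]
If the exponent is negative, then $n_0(U(x)-E)=0$ and both claims follow. It remains to prove the second claim when $d(x)^2\le C\jb{E}$. In that case $\beta=1+|\nabla U(x)|\le C\jb{E}^{1/2}$ by \eqref{Ufacts}.

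\emph{Smooth potentials.} Let $U'$ be the convolution of $U$ with a mollifier on scale $\hbar^{1/2}$ whose moments of order one and two vanish. Then $|U'-U|\le C\hbar^{3/2}$. Let $h'=-\hbar^2\Delta+U'$. Fujiwara's theorem applies to $W=\hbar^{-1}U'(\hbar^{1/2}\,\cdot\,)$ uniformly in $\hbar$. By \eqref{action}, the function
\[
k(t)=e^{-ith'/\hbar}(x,x)-(4\pi i\hbar t)^{-3/2}e^{-itU'(x)/\hbar},\qquad0<|t|<t_0,
\]
satisfies $|k(t)|\le C(\hbar|t|)^{-3/2}(t^2+\min\{1,\beta^2|t|^3/\hbar\})$. Therefore
\begin{equation}\label{kint}
\int_{-t_0}^{t_0}\frac{|k(t)|}{|t|}\,dt\le C\beta\hbar^{-2}.
\end{equation}
Put $N(s)=\one_{(-\infty,s]}(h')(x,x)$ and $N_0(s)=\hbar^{-3}n_0(U'(x)-s)$. Let $\vartheta\ge0$ be a Schwartz function of integral one which is positive on $[-1,1]$ and has $\hat\vartheta$ supported in $(-t_0,t_0)$. Let $\vartheta_\hbar=\hbar^{-1}\vartheta(\cdot/\hbar)$. The distribution $\int e^{-its/\hbar}d(N-N_0)(s)$ equals $k(t)$ for $0<|t|<t_0$. Hence
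\[
(N-N_0)*\vartheta_\hbar(s)=\frac1{2\pi i}\int\frac{k(t)}t\hat\vartheta(t)e^{its/\hbar}\,dt
\]
up to a polynomial in $s$. The polynomial vanishes, since both sides tend to zero as $s\to-\infty$. So $|(N-N_0)*\vartheta_\hbar|\le C\beta\hbar^{-2}$ by \eqref{kint}. As $N$ is increasing and $0\le N_0'(s)\le C\hbar^{-3}\jb{s}^{1/2}$,
\begin{equation}\label{increment}
N(s+\hbar)-N(s)\le C\big(N*\vartheta_\hbar(s+2\hbar)-N*\vartheta_\hbar(s-\hbar)\big)\le C\hbar^{-2}\big(\beta+\jb{s}^{1/2}\big)
\end{equation}
for all $s$. This allows us to remove the convolution, and we get $|N(E)-N_0(E)|\le C\hbar^{-2}\jb{E}^{1/2}$. Replacing $U'(x)$ by $U(x)$ in $N_0$ causes a smaller error.

\emph{Removal of the mollifier.} Let $z=s+i\hbar$. By \eqref{increment}, $\norm{(h'-z)^{-1}\delta_x}^2\le C\hbar^{-4}(\beta+\jb{s}^{1/2})$. Since $\norm{h-h'}\le C\hbar$, the resolvent identity gives the same bound for $h$. So the bound on the increments in \eqref{increment} holds for $h$ too. For both operators and $0<s\le1/\hbar$ it follows that
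\[
\norm{e^{-s|h-E|}\delta_x}^2\le C\jb{E}^C\hbar^{-3}(s^{-1}+s^{-3/2}).
\]
With $P'=\one_{(-\infty,E]}(h')$ we have $P-P'=PP'^\perp-P^\perp P'$. Differentiation in $s$ shows that
\[
PP'^\perp=e^{-|h-E|/\hbar}PP'^\perp e^{-|h'-E|/\hbar}+\int_0^{1/\hbar}e^{-s|h-E|}P(U'-U)P'^\perp e^{-s|h'-E|}\,ds .
\]
For $s\le1$ we also use $\norm{P\delta_x}^2\le C\hbar^{-3}\jb{E}^{3/2}$. This gives
\[
|PP'^\perp(x,x)|\le C\jb{E}^C\Big(\hbar^{-2}+\hbar^{-3/2}\int_0^{1/\hbar}\min\{s^{-3/4},s^{-1}\}\,ds\Big)\le C\jb{E}^C\hbar^{-2}.
\]
The term $P^\perp P'$ is estimated in the same way, with $h$ and $h'$ interchanged.
\end{proof}

\end{document}
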